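\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\les}{\lesssim}
\newcommand{\pr}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\RR}{\mathbb R}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\II}{\mathcal I}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\T}{\mathbf T}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The Yang--Mills Dirichlet problem]{On the Dirichlet problem for the Yang--Mills equations in $3+1$ dimensions}
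\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Yang--Mills equations have a global smooth solution when the connection is prescribed on the timelike boundary of a spatially compact, globally hyperbolic space-time of dimension $3+1$, or on the boundary of a compact obstacle. The Cauchy data and the boundary connection may be arbitrarily large. No convexity, symmetry or stationarity is assumed.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the initial-boundary value problem for the Yang--Mills equations
\begin{equation}\label{YM}
D^\alpha F_{\alpha\beta}=0,\qquad F=dA+\tfrac12[A\wedge A],
\end{equation}
on a space-time with timelike boundary. The connection $A$ takes values in the Lie algebra $\mathfrak g$ of a compact matrix group, equipped with an invariant inner product. The space-time is
\[
\mathbf M=[0,\infty)\times\Si,\qquad \mathbf g=-n^2dt^2+g_t,
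\]
where $\Si$ is a connected, oriented $3$-manifold with boundary and all structures are smooth up to the boundary. Every globally hyperbolic space-time with timelike boundary admits such a splitting \cite{AFS}. Since \eqref{YM} is conformally invariant we may take $n=1$, so that $\T=\pr_t$ is the unit normal to the slices. Our only hypothesis on the background is the following.

\medskip
{\bf A1.} The boundary $\pr\Si$ is compact, and on each finite time interval the metrics $g_t$ are bounded below by a fixed complete metric on $\Si$.
\medskip

This holds whenever $\Si$ is compact, and it holds for the exterior of a smooth compact obstacle in $\RR^3$. Let $\iota^*$ denote pull-back to the boundary. Given a smooth connection $\ba$ on $[0,\infty)\times\pr\Si$, the Dirichlet condition reads
\begin{equation}\label{Dir}
\iota^*A=\ba .
\end{equation}
The case $\ba=0$ describes a perfectly conducting wall. A gauge transformation equal to the identity at $t=0$ arranges $\ba(\T)=0$. A second one, equal to the identity at $t=0$ and on the boundary, arranges $A(\T)=0$. We work in this temporal gauge and prescribe $A=A^0$, $\pr_tA=E^0$ at $t=0$. The data must obey the obvious necessary conditions.

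\medskip
{\bf A2.} The $1$-forms $A^0,E^0$ are smooth and satisfy the Gauss law $d_{A^0}{*E^0}=0$. The Taylor series of $A$ at $t=0$, which \eqref{YM} determines from $A^0,E^0$, satisfies \eqref{Dir} to all orders.

\begin{theorem}[Main theorem]\label{main}
Under assumptions {\bf A1} and {\bf A2}, the problem \eqref{YM}, \eqref{Dir} has a unique smooth solution in temporal gauge on all of $\mathbf M$ with Cauchy data $(A^0,E^0)$.
\end{theorem}

Three lines of earlier work bear on this result.

\medskip
{\bf 1.} In the absence of a boundary, global regularity was proved by Eardley and Moncrief \cite{EM} on Minkowski space and by Chru\'sciel and Shatah \cite{CS} on globally hyperbolic manifolds. Gauge independent proofs were given in \cite{KR1} and \cite{Gh}. All of these integrate along a smooth past light cone. Near a curved wall such a cone can be reflected many times, and form caustics, within an arbitrarily short time. The finite energy theory of Klainerman and Machedon \cite{KM2} uses Fourier analysis on the whole of Minkowski space.

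\medskip
{\bf 2.} In the presence of a boundary, Schwarz and \'Sniatycki \cite{SS} proved local existence under bag boundary conditions. Choquet-Bruhat \cite{CB} constructed global solutions on anti-de Sitter space, and Wald and Wang \cite{WW} have recently discussed boundary conditions there and conjectured their well-posedness. The elliptic and parabolic Dirichlet problems were treated by Marini \cite{Ma} and by Charalambous and Gross \cite{CG}. For the scalar quintic wave equation in a domain, global regularity is due to Burq, Lebeau and Planchon \cite{BLP}. Strichartz estimates in domains, however, lose derivatives in general; see \cite{Iv,BSS} and, for Maxwell's equations, \cite{BS}. We know of no published large data result for \eqref{YM}, \eqref{Dir}, even in a ball of Minkowski space with $\ba=0$.

\medskip
{\bf 3.} Our proof shares two ingredients, an approximate Killing field and a null structure, with the breakdown criterion of Klainerman and Rodnianski \cite{KR2} for the Einstein vacuum equations. There the unit normal $\T$, regarded as an approximate Killing field, bounds the energy and the flux of the curvature. The quadratic term in the equation for the curvature always contains a factor controlled by the flux. A representation formula, valid for a short time determined by the energy, turns this cancellation into a higher order bound, which is then iterated.

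\medskip
We now describe our approach to the Dirichlet problem.

\medskip
{\bf 1.} Subtract an extension of the boundary values from $E+iB$, call the result $\Phi$, and let $Z$ be its Lie derivative along $\T$. The field $\T$ is tangent to the boundary, so it bounds $\|\Phi\|_{L^2}$ and gives an energy identity for $Z$. The only dangerous term in that identity has the form $\int\det(\Phi,\Phi,Z)$. If $\|Z\|_{L^2}\le R$, the Sobolev inequality bounds it by $R^{5/2}$. We need to gain half a power of $R$.

\medskip
{\bf 2.} For any unit vector $\om$, each monomial of the determinant contains a component along $\om$. These components of the field are among those controlled by the flux through null hypersurfaces travelling in the direction $\om$. This is the counterpart of the cancellation in \cite{KR2}.

\medskip
{\bf 3.} The Kirchhoff--Sobolev formula is not available, and we use the flat Fourier representation on small cubes instead. At frequency $\la$ the cubes have side $\la^{-1/2}$. On that scale both the variation of the metric and, thanks to the energy bound, the connection are perturbations. Localization on frequency dependent scales goes back to \cite{BC,Ta}; see \cite{IKT} for its use with modulation spaces. As in \cite{BSS,BS}, we extend the fields across the wall by reflection.

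\medskip
{\bf 4.} Here we meet the difficulty peculiar to the Dirichlet condition. The reflection $r$ adapted to it acts by $A\mapsto-r^*A$, which is not a symmetry of \eqref{YM} unless $\mathfrak g$ is abelian. Only the linear part of the equation can be reflected, and the cubic term keeps a sharp cut-off at the wall. The wall can therefore supply normal momentum. Three waves may resonate at large angles, where the null structure gives no gain. The main new ingredient, Proposition \ref{flat}, bounds these interactions by means of a second flux, through the planes parallel to the wall. It loses a single logarithm.

\medskip
{\bf 5.} It follows that $\|Z\|_{L^2}^2$ needs a time at least $c/j$ to grow from $2^j$ to $2^{j+1}$. The sum of these times diverges.

\medskip
We do not treat Higgs fields or data of merely finite energy, and we do not expect the double exponential bound of Remark \ref{growth} to be sharp.

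\section{The evolution system}

Until Section \ref{sec:proof} we assume that $\Si$ is compact. We do not impose the Gauss law, so that we may later cut off the data.

\subsection{Electric and magnetic fields}
From now on all forms are time dependent forms on $\Si$, and $*$ is the Hodge operator of $g_t$. We write $d_A=d+[A\wedge\cdot\,]$, $\curl_A=*d_A$, $\dv_A=*d_A*$, and $\nabla_A$ for the covariant gradient. Put
\[
E=\pr_tA,\qquad *B=dA+\tfrac12[A\wedge A],\qquad \Psi=E+iB .
\]
Apart from the Gauss law, \eqref{YM} and \eqref{Dir} become
\begin{equation}\label{sys}
\pr_tA=\re\Psi,\qquad *\pr_t(*\Psi)=i\curl_A\Psi,\qquad \iota^*\re\Psi=\pr_t\ba .
\end{equation}
Conversely, a solution of \eqref{sys} satisfies $\pr_t(*B)=d_AE$. Hence the relation between $B$ and $A$ persists if it holds initially, and so does \eqref{Dir}. Moreover $d_A{*B}=0$ and
\begin{equation}\label{gauss}
\pr_t(d_A{*E})=[E\wedge*E]-[*B\wedge B]=0 .
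\end{equation}

\subsection{Removing the boundary values}
Fix a smooth $1$-form $\Theta$, with values in $\mathfrak g\otimes\mathbb C$, such that $\iota^*\re\Theta=\pr_t\ba$ and $\iota^*(*\im\Theta)=d\ba+\frac12[\ba\wedge\ba]$. Then $\Phi=\Psi-\Theta$ satisfies
\begin{equation}\label{bc}
\iota^*\re\Phi=0,\qquad \iota^*(*\im\Phi)=0,
\end{equation}
and
\begin{equation}\label{Phi}
\pr_t\Phi=i\curl_A\Phi+\KK\Phi+S,\qquad \dv_A\Phi=S' .
\end{equation}
Here $\KK=-*(\pr_t*)$ is linear in the deformation tensor $\pr_tg$ of $\T$. In view of \eqref{gauss}, the source $\Sc=(S,S')$ is an affine function of $A$ whose coefficients are smooth and determined by $g$, $\ba$ and the data.

In Sections \ref{sec:energy} and \ref{sec:cubic} we consider a smooth solution on $[0,t_*)$, with $t_*<\infty$. There the notation $\les$ allows constants depending on $t_*$, the metric, $\ba$ and the Cauchy data. We write $\|\cdot\|_p$ for the spatial $L^p$ norm.

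\section{Basic energy estimates}\label{sec:energy}

\subsection{The energy}
If $\iota^*\re X=0$, Stokes' theorem gives $\re\int_\Si\langle i\curl_AX,X\rangle=0$. Therefore
\begin{equation}\label{enid}
\frac d{dt}\|X\|_2^2=2\re\int_\Si\langle\pr_tX-i\curl_AX,X\rangle+O(\|X\|_2^2).
\end{equation}
We apply this to $\Phi$, and use $\|\Sc\|_2\les1+\|A\|_2$ and $\pr_tA=\re(\Phi+\Theta)$. Gronwall's inequality yields
\begin{equation}\label{energy}
\|\Phi\|_2+\|A\|_2+\|\Sc\|_2+\|\pr_t\Sc\|_2\les1 .
\end{equation}

\subsection{Local coordinates and gauges}
We call $e_0,e_1,e_2,e_3$ an \emph{admissible frame} on $\RR^{1+3}$ if
\begin{equation}\label{frame}
e_0=\pr_t+\beta^1\pr_1+\beta^2\pr_2,\qquad e_a=e_a^1\pr_1+e_a^2\pr_2\ \ (a=1,2),\qquad e_3=c\,\pr_3,
\end{equation}
where the coefficients are bounded and Lipschitz in $(t,x)$, and $c$ and $|\det(e_a^b)|$ are bounded below by a positive constant.

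\begin{lemma}\label{patch}
There is $\tau_0>0$ with the following property. For each compact interval $I\subset[0,t_*)$ with $|I|\le\tau_0$ there is a smooth partition of unity $\sum_j\varphi_j^3=1$ on $\Si$, with $\varphi_j$ supported in a region $\Omega_j$, such that on $I\times\Omega_j$:
\begin{enumerate}
\item There are smooth coordinates $(t,x)$ with $x^3\ge0$, in which the boundary is $x^3=0$. There is an oriented orthonormal frame $e_0=\T,e_1,e_2,e_3$ which is the restriction of an admissible frame with coefficients even in $x^3$.
\item There is a smooth gauge in which the connection $A'$, including its component $A'(\T)$, satisfies $\sup_{t\in I}\|A'\|_{H^1(\Omega_j)}\les1$.
\end{enumerate}
The partitions, coordinates and frames can be taken from a finite family independent of $I$.
\end{lemma}

\begin{proof}
Fix $(t_0,p)\in[0,t_*]\times\Si$. Near $p$ choose a function $x^3$, independent of $t$, with $dx^3\ne0$, positive in the interior and zero on $\pr\Si$. Take coordinates $x^1,x^2$ on its level set through $p$. For each $t$, extend them as constants along the gradient lines of $x^3$ for $g_t$. Then $\T x^3=0$ and $\pr_3$ is orthogonal to the level sets of $x^3$, which gives a frame of the form \eqref{frame}. Outside a small neighborhood of $(t_0,p)$ we interpolate the coefficients to their values at that point, and then reflect them evenly in $x^3$.

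In a fixed chart take $\Omega=p+r\mathcal O$. Here $\mathcal O$ is the unit ball if $p$ is an interior point. If $p\in\pr\Si$, it is a smooth convex body in the closed half-space which contains a half-ball about the origin. Identify $\mathcal O$ with the unit ball by a fixed diffeomorphism. The pull-back of the spatial curvature to the unit ball has $L^2$ norm $\les r^{1/2}$, by \eqref{energy}. For small $r$, Lemma \ref{coulomb} of the Appendix therefore gives (2). Compactness of $[0,t_*]\times\Si$ completes the proof.
\end{proof}

\subsection{Commutation with $\T$}
Define
\[
Z=\pr_t\re\Phi+i*\pr_t(*\im\Phi)=\pr_t\Phi-i\KK\im\Phi .
\]
The first expression shows that $Z$ satisfies both conditions \eqref{bc}.

\begin{proposition}\label{bounds}
Suppose that $R\ge2$ and $\|Z(t)\|_2\le R$ for $0\le t\le t_1$. Then, for these $t$,
\begin{equation}\label{H1}
\|\nabla_A\Phi\|_2+\|\Phi\|_6+\|A\|_6+\|\nabla_A\Sc\|_{3/2}\les R,\qquad \|\Phi\|_3\les R^{1/2}.
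\end{equation}
Moreover
\begin{equation}\label{Z}
\begin{aligned}
\pr_tZ-i\curl_AZ&=i*[\re\Phi\wedge\Phi]+\mathrm{Err},\\
\dv_AZ&=-*[\re\Phi\wedge*\Phi]+\mathrm{Err},
\end{aligned}
\end{equation}
where $\|\mathrm{Err}\|_2\les R$.
\end{proposition}

\begin{proof}
By \eqref{Phi} and \eqref{energy}, $\|\curl_A\Phi\|_2+\|\dv_A\Phi\|_2\les R$. Pass to the gauge $A'$ and apply the Hodge estimate \eqref{hodge} to the real and imaginary parts of $\varphi_j\Phi$. This gives
\[
\|\varphi_j\Phi\|_{H^1}\les R+\|A'\|_6\|\varphi_j\Phi\|_3\les R+\|\varphi_j\Phi\|_{H^1}^{1/2}.
\]
Hence $\|\nabla_A(\varphi_j\Phi)\|_2\les R$, a gauge invariant statement. Summing over $j$ we obtain $\|\nabla_A\Phi\|_2\les R$. The Sobolev inequality for $|\Phi|$, together with interpolation, gives the bounds for $\|\Phi\|_6$ and $\|\Phi\|_3$.

Return to the temporal gauge. Integrating $\pr_tA=E$ gives $\|A\|_6\les R$ and $\|A\|_3\les R^{1/2}$. Also
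\[
\|\nabla E\|_{3/2}\les1+\|\nabla_A\Phi\|_2+\|A\|_6\|\Phi\|_2\les R,
\]
so that $\|\nabla A\|_{3/2}\les R$. Thus $\|\nabla_A\Sc\|_{3/2}\les1+\|\nabla A\|_{3/2}+\|A\|_3^2\les R$.

Finally, differentiate \eqref{Phi} in $t$. When $\pr_t$ falls on the connection it produces $E=\re\Phi+\re\Theta$, which accounts for the quadratic terms in \eqref{Z}. All the remaining terms are $O(|\Phi|+|\nabla_A\Phi|+|\pr_t\Phi|+|\pr_t\Sc|)$.
\end{proof}

Under the same hypothesis, \eqref{enid} gives
\begin{equation}\label{Zenergy}
\frac d{dt}\|Z\|_2^2=2\,\CC(t)+O(R^2),\qquad \CC(t)=\re\int_\Si\langle i*[\re\Phi\wedge\Phi],Z\rangle ,
\end{equation}
and H\"older's inequality gives
\begin{equation}\label{crude}
|\CC(t)|\les\|\Phi\|_4^2\|Z\|_2\les R^{5/2}.
\end{equation}
Take an oriented orthonormal frame and an orthonormal basis of $\mathfrak g$. The integrand of $\CC$ is then a linear combination, with constant coefficients, of determinants $\det(X_1,X_2,X_3)$. The vectors $X_1,X_2$ are real or imaginary parts of $\mathfrak g$-components of $\Phi$, and $X_3$ is one of $Z$. The next two sections are devoted to such determinants.

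\section{Null structure in a half-space}

In this section we work on flat $\RR^{1+3}$, with dual variables $(\tau,\xi)$. The variable dual to $x^3$ is written $\zeta$ when it refers to a cut-off $m(x^3)$. Implicit constants depend only on those in the hypotheses.

\subsection{A Bernstein inequality}
\begin{lemma}\label{bern}
Suppose that $|m|\les1$ and that $|\hat m(\zeta)|\les|\zeta|^{-1}$ for $\zeta\neq0$. Let $\la_1\le\la_2\le\la_3$, and let $v_j\in L^2(\RR^3)$ have Fourier support in $|\xi|\les\la_j$. If $\la_3\gg\la_2$, assume also that $|\xi|\sim\la_3$ on the support of $\hat v_3$. Then
\[
\Big|\int m(x^3)\,v_1v_2v_3\,dx\Big|\les\la_1^{3/2}(\la_2/\la_3)^{1/2}\prod_j\|v_j\|_2 .
\]
\end{lemma}

\begin{proof}
We have $\|v_1\|_\infty\les\la_1^{3/2}\|v_1\|_2$, which suffices if $\la_3\les\la_2$. Otherwise only the frequencies $|\zeta|\gtrsim\la_3$ of $m$ contribute. That part of $m$ has norm $\les\la_3^{-1/2}$ in $L^2(\RR)$, while $\sup_{x^3}\|v_2\|_{L^2(\RR^2)}\les\la_2^{1/2}\|v_2\|_2$.
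\end{proof}

\subsection{The trilinear estimate}
For $u:\RR^{1+3}\to\mathbb C^3$ set
\[
\MM_0u=(\pr_tu-i\curl u,\ \dv u),\qquad \|u\|_X=\|u\|_{L^2(\RR^4)}+\|\MM_0u\|_{L^2(\RR^4)} .
\]

\begin{proposition}\label{flat}
Suppose that $|m|\les1$ and $|\hat m(\zeta)|\les\langle\zeta\rangle^{-1}$. Let $1\le\la_1\le\la_2\le\la_3$, and let $u_j$ have Fourier support in $|\xi|\sim\la_j$. Then
\begin{multline*}
\Big|\int m(x^3)\det(\re u_1,\re u_2,\re u_3)\,dx\,dt\Big|\\
\les\la_1^{3/8}\la_2^{1/8}\log(2\la_2)\Big(\frac{\la_2}{\la_3}\Big)^{3/2}\prod_j\|u_j\|_X .
\end{multline*}
\end{proposition}

\begin{proof}
Normalize $\|u_j\|_X=1$ and put $v_j=\re u_j$. The symbol of $\pr_t-i\curl$ is normal, with eigenvalues $i(\tau\pm|\xi|)$ on $\xi^\perp$ and $i\tau$ along $\xi$. Hence there are even functions $F_j\ge0$, with $\|F_j\|_{L^2}\les1$, such that
\[
\langle|\tau|-|\xi|\rangle\,|\hat v_j|+|\xi\cdot\hat v_j|\les F_j .
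\]
Split $v_j$ into pieces on which $L_j\le\langle|\tau|-|\xi|\rangle<2L_j$, with $L_j\ge1$ dyadic. Fix one piece of each factor and continue to call it $v_j$. Let $f_j$ be the restriction of $L_j^{-1}F_j$ to the set where $|\xi|\sim\la_j$ and this condition holds. Then
\begin{equation}\label{fj}
|\hat v_j|\les f_j,\qquad|\xi\cdot\hat v_j|\les L_jf_j,\qquad\|f_j\|_{L^2}\les L_j^{-1}.
\end{equation}
Write $L\ge L'\ge L''$ for the $L_j$ in decreasing order.

\medskip
\emph{Step 1. Large modulation.} The factor with modulation $L''$ has $L^\infty_tL^2_x$ norm $\les(L'')^{-1/2}$. Place the other two in $L^2_{t,x}$ and use Lemma \ref{bern}. The triples with $L\ge\Lambda$ then contribute in total
\[
\les\la_1^{3/2}(\la_2/\la_3)^{1/2}\Lambda^{-1}.
\]
The three time frequencies add up to zero. If $\la_3\gg\la_2$ this forces $L\gtrsim\la_3$, and the proposition follows. We may thus assume $\la_2\sim\la_3$, and we write $\la=\la_1$, $\mu=\la_2$. Taking $\Lambda$ to be a small multiple of $\la$, we are left with the triples for which $L\ll\la$.

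\medskip
\emph{Step 2. The symbol.} Now $|\tau_j|\sim|\xi_j|\sim\la_j$. One of the $\tau_j$, which we call $\tau_h$, has sign opposite to the other two. Label the others so that $|\tau_a|\le|\tau_b|$. Divide the frequency integral into finitely many regions according to these labels and signs. After changing signs of variables, which does not affect the even functions $f_j$, each region is contained in the set $\Gamma$ defined by
\[
\begin{gathered}
\tau_h=\tau_a+\tau_b,\qquad \xi_h=\xi_a+\xi_b+(0,0,\zeta),\\
\tau_j=|\xi_j|+O(L_j),\qquad |\xi_a|\sim\la,\qquad|\xi_b|\sim|\xi_h|\sim\mu .
\end{gathered}
\]
The variables of integration are $\tau_a,\xi_a,\tau_b,\xi_b,\zeta$, and $|\zeta|\les\mu$ on $\Gamma$.

Let $\om_j=\xi_j/|\xi_j|$ and $\theta=|\om_a-\om_b|$. Since
\[
\xi_h=(|\xi_a|+|\xi_b|)\,\om_b+O(\la\theta+|\zeta|),
\]
we have $|\om_h-\om_b|\les\theta+|\zeta|/\mu$. Three vectors orthogonal to $\om_b$ have zero determinant. By \eqref{fj}, the component of $\hat v_j$ along $\om_b$ is $O\big((L/\la+|\om_j-\om_b|)f_j\big)$. Therefore
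\[
|\det(\hat v_a,\hat v_b,\hat v_h)|\les(L/\la+\theta+|\zeta|/\mu)\,f_af_bf_h .
\]
Let $\kappa$ be the third component of $\xi_h$. Computing $|\xi_a+\xi_b|^2$ in two ways gives the identity
\begin{equation}\label{reson}
|\xi_a||\xi_b|\,\theta^2+\zeta^2=(|\xi_a|+|\xi_b|)^2-|\xi_h|^2+2\zeta\kappa .
\end{equation}
Its right side is $O(\mu L+|\zeta\kappa|)$ on $\Gamma$. We divide by $\la\mu$ and conclude that
\[
|\det(\hat v_a,\hat v_b,\hat v_h)|\les\Big[\Big(\frac L\la\Big)^{1/2}+\Big(\frac{|\zeta\kappa|}{\la\mu}\Big)^{1/2}\Big]f_af_bf_h .
\]
It remains to estimate
\begin{align*}
J_1&=(L/\la)^{1/2}\int_\Gamma\langle\zeta\rangle^{-1}f_af_bf_h,\\
J_2&=\la^{-1/2}\int_\Gamma\langle\zeta\rangle^{-1/2}(|\kappa|/\mu)^{1/2}f_af_bf_h .
\end{align*}
The first term is present without a wall. The second contains the resonances which the wall creates.

\medskip
\emph{Step 3. Two flux bounds.} We claim that
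\begin{align}
\int\mathbf 1_\Gamma\,d\tau_a\,d\xi_a&\les\la^2L_aL_b&&\text{for fixed }(\tau_h,\xi_h,\zeta),\label{flux1}\\
\int\mathbf 1_\Gamma\,\frac{|\kappa|}\mu\,d\zeta&\les L_h&&\text{for fixed }(\tau_a,\xi_a,\tau_b,\xi_b).\label{flux2}
\end{align}
The first is the standard bound behind bilinear $L^2$ estimates for waves; see \cite{KM1,Sel}. The second is the Fourier form of the flux bound through a plane $x^3=\mathrm{const}$, since $\kappa/|\xi_h|$ is the normal velocity of the wave.

To prove \eqref{flux1}, note that $\eta=\xi_a+\xi_b$ is fixed. Put $r=|\xi_a|$ and $p=r+|\eta-\xi_a|$. For given $\xi_a$, the variable $\tau_a$ lies in an interval of length $O(\min(L_a,L_b))$. Also $p=\tau_h+O(\max(L_a,L_b))$. After integration in the angle about $\eta$,
\[
d\xi_a=2\pi\,r(p-r)\,|\eta|^{-1}dr\,dp .
\]
For given $p$ we have $|2r-p|\le|\eta|$ and $r\les\la$. So $r$ ranges over a set of length $O(\min(|\eta|,\la))$, while $p-r\les|\eta|+\la$. The integral in $r$ is thus $O(\la^2)$, and \eqref{flux1} follows.

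In \eqref{flux2}, $\tau_h$ and the first two components of $\xi_h$ are fixed, and $d\zeta=d\kappa$. We have $|\kappa|/\mu\sim\big|\pr|\xi_h|/\pr\kappa\big|$, and $|\xi_h|=\tau_h+O(L_h)$. Changing variables on each of the half-lines $\pm\kappa>0$ proves the claim.

\medskip
\emph{Step 4. Estimate for $J_2$.} By Cauchy--Schwarz, \eqref{flux1} and \eqref{flux2},
\begin{align*}
J_2&\le\la^{-1/2}\Big(\int_\Gamma\langle\zeta\rangle^{-1}f_h^2\Big)^{1/2}\Big(\int_\Gamma\frac{|\kappa|}\mu f_a^2f_b^2\Big)^{1/2}\\
&\les\la^{1/2}\log^{1/2}(2\mu)\,(L_aL_bL_h)^{1/2}\prod_j\|f_j\|_{L^2}.
\end{align*}
By \eqref{fj}, the sum over the $L_j$ is $O(\la^{1/2}\log^{1/2}(2\mu))$.

\medskip
\emph{Step 5. Estimate for $J_1$.} Let $Q(\zeta)$ be the integral of $f_af_bf_h$ over the slice of $\Gamma$ on which $\zeta$ is fixed. Cauchy--Schwarz and \eqref{flux1} give
\[
Q(\zeta)\les\la\,(LL')^{1/2}\prod_j\|f_j\|_{L^2}.
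\]
Strichartz's inequality \cite{St} states that $\|e^{it|\nabla|}\phi\|_{L^4(\RR^4)}\les\|\phi\|_{\dot H^{1/2}}$. By superposition, the inverse Fourier transform of $f_j\mathbf 1_{\tau>0}$ has $L^4$ norm $\les(\mu L_j)^{1/2}\|f_j\|_{L^2}$. Place the factor of largest modulation in $L^2$ and the other two in $L^4$. The shift by $\zeta$ is multiplication by a unimodular function, so
\[
Q(\zeta)\les\mu\,(L'L'')^{1/2}\prod_j\|f_j\|_{L^2}.
\]
Take the geometric mean of the two bounds with weights $7/8$ and $1/8$, and integrate in $\zeta$. We obtain
\[
J_1\les\la^{3/8}\mu^{1/8}\log(2\mu)\,\frac{L^{15/16}(L')^{1/2}(L'')^{1/16}}{L\,L'\,L''}.
\]
This is summable over the modulations, and the proof is complete.
\end{proof}

\section{Lipschitz frames}

Given an admissible frame \eqref{frame}, define for $\mathbb C^3$-valued $\psi$
\[
\MM\psi=\big(e_0\psi_a-i\epsilon_{abc}e_b\psi_c,\ e_a\psi_a\big),\qquad
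\|\psi\|_{I,s}=\sup_{t\in I}\big(\|\psi\|_{H^s}+\|\MM\psi\|_{H^{s-1/2}}\big).
\]
In this section constants depend only on the bounds for the frame.

\begin{proposition}\label{var}
Let $N\ge2$, let $I$ be a compact interval, and let $w:\RR\to[0,1]$ be a Lipschitz function which vanishes outside $I$ and has $|w'|\le N^{1/2}$. Suppose that $\psi_j\in H^1(I\times\RR^3)$ satisfy
\[
\|\psi_j\|_{I,0}\le1\quad(j=1,2,3),\qquad\|\psi_j\|_{I,3/4}\le N^{3/4}\quad(j=1,2).
\]
Then
\[
\Big|\int_I\int_{x^3>0}w^3\det(\re\psi_1,\re\psi_2,\re\psi_3)\,dx\,dt\Big|\les|I|\,N\log N .
\]
\end{proposition}

Multiplying $\psi_j$ by $-i$, we may replace any of the real parts by an imaginary part.

\begin{proof}
\emph{Step 1. Frequency decomposition.} Let $P_\la$, $\la=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections in $x$, with kernels $K_\la$. If $\gamma$ is Lipschitz, $[P_\la,\gamma]$ has kernel $K_\la(x-y)(\gamma(y)-\gamma(x))$. Hence $[P_\la,\gamma]\pr_i$ maps $H^1$ to $L^2$ with norm $O(\la^{-1})$. After an integration by parts, it is also bounded on $L^2$. By interpolation,
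\[
\|[P_\la,\MM]\psi\|_2\les\la^{-s}\|\psi\|_{H^s},\qquad0\le s\le1 .
\]
Put $\alpha(\la)=\min(1,(N/\la)^{3/4})$. Each piece $u=wP_\la\psi_j$, extended by zero in time, then satisfies
\begin{equation}\label{env}
\sup_t\big(\|u\|_2+\max(\la,N)^{-1/2}\|\MM u\|_2\big)\les
\begin{cases}\alpha(\la),&j=1,2,\\1,&j=3.\end{cases}
\end{equation}

Choose one piece of each $\psi_j$, and relabel them $u_1,u_2,u_3$ so that $\la_1\le\la_2\le\la_3$. Let $a_1,a_2,a_3$ be the corresponding right sides of \eqref{env}, and let $\II$ be the contribution of this triple. Set $\de=\max(\la_2,N)^{-1/2}$. We claim that
\begin{equation}\label{dyadic}
|\II|\les|I|\,\de^{-1}\la_1^{3/8}\la_2^{1/8}\log(2\la_2)\,(\la_2/\la_3)^{1/2}\,a_1a_2a_3 .
\end{equation}
If $\la_1\les\de^{-1}$ this follows from Lemma \ref{bern}, with $m=\mathbf 1_{x^3>0}$. We therefore assume $\la_1\gg\de^{-1}$.

\medskip
\emph{Step 2. Freezing the coefficients.} Fix a nonzero Schwartz function $\chi\ge0$ on $\RR$ with $\hat\chi$ supported in $[-1,1]$. By Poisson summation, $\sum_{l\in\mathbb Z}\chi(s-l)^q$ is a positive constant for $q=3,4$. With $z=(t,x)$ and $\nu\in\mathbb Z^4$, put
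\[
\chi_\nu(z)=\prod_{l=0}^3\chi(z^l/\de-\nu^l),\qquad m_\nu(x^3)=\mathbf 1_{x^3>0}\,\chi(x^3/\de-\nu^3).
\]
Up to a constant factor,
\[
\II=\sum_\nu\int m_\nu\det\big(\re\chi_\nu u_1,\re\chi_\nu u_2,\re\chi_\nu u_3\big)\,dz .
\]
Let $\MM_\nu$ be $\MM$ with its coefficients frozen at $z=\de\nu$. The difference $\MM_\nu-\MM$ contains only spatial derivatives, with coefficients $O(|z-\de\nu|)$. Thus
\[
|\chi_\nu u_j|+\de|\MM_\nu(\chi_\nu u_j)|\les\langle z/\de-\nu\rangle^{-10}U_j,\qquad
U_j=|u_j|+\de|\MM u_j|+\de^2|\nabla u_j| .
\]
The functions $U_j$ vanish for $t\notin I$. By \eqref{env} and the choice of $\de$,
\[
\sup_t\|U_j\|_2\les\tilde a_j,\qquad\tilde a_1=a_1,\quad\tilde a_2=a_2,\quad\tilde a_3=(\la_3/\la_2)a_3 .
\]

For each $\nu$ make the linear change of variables $z=\de\sum_{l=0}^3y^le_l(\de\nu)$. It turns $\de\MM_\nu$ into $\MM_0$ and has Jacobian $\sim\de^4$. By \eqref{frame}, we have $t=\de y^0$ and $x^3=\de c(\de\nu)\,y^3$. So $m_\nu$ becomes a function of $y^3$ alone, bounded in $L^1$ and in total variation uniformly in $\nu$. It therefore satisfies the hypothesis of Proposition \ref{flat}. Since $\la_1\gg\de^{-1}$, the function $\chi_\nu u_j$ has spatial frequency $\sim\de\la_j$ in the new variables. Its $X$ norm is bounded by a constant times
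\[
b_{j,\nu}=\de^{-2}\big\|\langle z/\de-\nu\rangle^{-10}U_j\big\|_{L^2(dz)} .
\]
These numbers obey
\[
\sup_\nu b_{j,\nu}\les\de^{-3/2}\tilde a_j,\qquad\Big(\sum_\nu b_{j,\nu}^2\Big)^{1/2}\les\de^{-2}|I|^{1/2}\tilde a_j .
\]
Use the first bound for one factor and the second for the other two. Proposition \ref{flat} gives
\[
|\II|\les\de^4\,(\de\la_1)^{3/8}(\de\la_2)^{1/8}\log(2\la_2)\,(\la_2/\la_3)^{3/2}\,\de^{-11/2}|I|\,\tilde a_1\tilde a_2\tilde a_3,
\]
which is \eqref{dyadic}.

\medskip
\emph{Step 3. Summation.} Two of the $a_j$ are values of the nonincreasing function $\alpha$, and the third is $1$. Hence $a_1a_2a_3\le\alpha(\la_1)\alpha(\la_2)$. The sum of \eqref{dyadic} over $\la_3$ is geometric, and $\sum_{\la_1\le\la_2}\la_1^{3/8}\alpha(\la_1)\les\min(\la_2,N)^{3/8}$. What remains is
\[
|I|\sum_{\la_2\le N}(N\la_2)^{1/2}\log(2\la_2)+|I|\,N\sum_{\la_2>N}(N/\la_2)^{1/8}\log(2\la_2)\les|I|\,N\log N .\qedhere
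\]
\end{proof}

\section{The a priori bound}\label{sec:cubic}

We return to the solution of Section \ref{sec:energy}.

\subsection{Estimate for the cubic term}
\begin{proposition}\label{cubic}
Let $I=[t_0,t_1]\subset[0,t_*)$ with $|I|\le\tau_0$. Suppose that $R\ge2$ and $\|Z(t)\|_2\le R$ for $0\le t\le t_1$. Then, for every $N\ge R$,
\[
\Big|\int_I\CC(t)\,dt\Big|\les N^{-1/2}R^{5/2}+|I|\,R\,N\log N .
\]
\end{proposition}

\begin{proof}
Let $w(t)=\min\big(1,N^{1/2}\operatorname{dist}(t,\RR\setminus I)\big)$. By \eqref{crude}, the integral of $(1-w^3)\CC$ over $I$ is $O(N^{-1/2}R^{5/2})$. In the integral of $w^3\CC$ we insert the partition of Lemma \ref{patch}. The integrand is gauge invariant, so each term may be computed in its own gauge $A'$, coordinates and frame. Fix one of them, with cut-off $\varphi$ and region $\Omega$.

Let $\psi$ be the vector of frame components of a $\mathfrak g$-component of $\varphi\Phi$. Let $\phi$ be the corresponding vector for $\varphi Z$, multiplied by the volume density of $g_t$. We must bound the integral over the half-space of $w^3$ times a determinant, formed from the real or imaginary parts of two fields of type $\psi$ and one of type $\phi$.

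\medskip
\emph{Bounds in the half-space.} In the gauge $A'$, by \eqref{energy} and \eqref{H1},
\begin{align*}
\|\Phi\|_{H^1(\Omega)}&\les R+\|A'\|_6\|\Phi\|_3\les R,\\
\|\Sc\|_{W^{1,3/2}(\Omega)}&\les R+\|A'\|_6\|\Sc\|_2\les R .
\end{align*}
By \eqref{Phi}, $\MM\psi$ is a combination of $\Phi$, $A'\cdot\Phi$ and $\Sc$ with smooth, compactly supported coefficients. H\"older's inequality and $\|A'\|_{H^1}\les1$ give
\[
\|\MM\psi\|_{3/2}\les1,\qquad\|\MM\psi\|_2\les R^{1/2},\qquad\|\MM\psi\|_{W^{1,3/2}}\les R .
\]
Since $W^{1,3/2}\subset H^{1/2}$, interpolation yields $\|\MM\psi\|_{H^{1/4}}\les R^{3/4}$. In the same way \eqref{Z} gives
\[
\|\phi\|_2+\|\MM\phi\|_{3/2}\les R+\|A'\|_6\|Z\|_2+\|\Phi\|_3^2\les R .
\]

\medskip
\emph{Reflection.} Let $\sigma=\operatorname{diag}(1,1,-1)$. Extend $\psi$, and likewise $\phi$, by
\[
\psi(t,x^1,x^2,-x^3)=-\sigma\,\overline{\psi(t,x^1,x^2,x^3)} .
\]
The components extended as odd functions are $\re\psi_1$, $\re\psi_2$ and $\im\psi_3$. They vanish on $x^3=0$ by \eqref{bc}, so the extension is Lipschitz. The fields $e_0,e_1,e_2$ commute with the reflection and $e_3$ anticommutes with it. It follows that the vector part of $\MM\psi$ is extended by the same rule as $\psi$, and the scalar part by $h\mapsto-\bar h$. No term supported on $x^3=0$ appears.

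Even and odd extensions are both bounded on $H^{1/4}$, and $L^{3/2}(\RR^3)\subset H^{-1/2}$. Moreover $\|\psi\|_2\les1$ and $\|\psi\|_{H^1}\les R$. Therefore
\[
\|\psi\|_{I,0}\les1,\qquad\|\psi\|_{I,3/4}\les R^{3/4}\le N^{3/4},\qquad\|\phi\|_{I,0}\les R .
\]
Proposition \ref{var} now bounds the integral by $O(|I|\,R\,N\log N)$.
\end{proof}

\subsection{Iteration}
\begin{theorem}\label{apriori}
The norm $\|Z(t)\|_2$ is bounded on $[0,t_*)$.
\end{theorem}

\begin{proof}
Suppose not. Put $y=4+\|Z\|_2^2$ and, for large $j$, let $t_j$ be the first time at which $y=2^j$. Suppose that $I=[t_j,t_{j+1}]$ has length at most $\tau_0$. We apply \eqref{Zenergy} and Proposition \ref{cubic} with $R^2=2^{j+1}$ and $N=KR$, where $K\ge1$. This gives
\[
\tfrac12R^2=y(t_{j+1})-y(t_j)\le CK^{-1/2}R^2+C|I|\,KR^2\log(KR),
\]
with $C$ independent of $j$ and $K$. Fix $K$ so that $CK^{-1/2}\le1/4$. We conclude that $t_{j+1}-t_j\ge\min(\tau_0,c/j)$ for some $c>0$ and all large $j$. Hence $t_j\to\infty$, contradicting $t_j<t_*$.
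\end{proof}

\begin{remark}\label{growth}
Suppose that the metric is static, $\ba=0$ and the Gauss law holds. Then we may take $\Theta=0$, so that $\Sc=0$ and the energy is conserved. The constants in Proposition \ref{cubic} are then independent of $t_*$. The proof gives $\|\nabla_A\Psi(t)\|_2\le\exp(Ce^{Ct})$.
\end{remark}

\section{Proof of the Main Theorem}\label{sec:proof}

For a time dependent tensor $u$ on a compact $\Si$, write
\[
|u|_k(t)=\sum_{j\le k}\|\pr_t^ju(t)\|_{H^{k-j}} .
\]
The following local statement is proved in the Appendix.

\begin{proposition}\label{local}
Let $\Si$ be compact. Smooth data which are compatible with $\ba$ to all orders give rise to a smooth solution of \eqref{sys} on some interval $[0,t_*)$. If $t_*<\infty$ and $|A|_2+|\Phi|_2$ is bounded on this interval, then the solution extends smoothly beyond $t_*$.
\end{proposition}

\subsection{Uniqueness}
Let $g_*$ be the metric given by {\bf A1} on a finite time interval, and let $d$ be the $g_*$-distance from a fixed point. Consider two smooth solutions of \eqref{sys} whose data agree on the compact set $\{d\le r\}$. We perform the $L^2$ energy estimate for the differences of $A$ and of $\Psi$, with the weight $(r-t-d)_+$. The boundary term vanishes because $\iota^*E$ is the same for both solutions. The terms in which the weight is differentiated have a good sign, because $|\nabla d|_{g_t}\le1$. Gronwall's inequality shows that the solutions agree on $\{d\le r-t\}$.

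\subsection{Existence for compact $\Si$}
Suppose that the maximal time of existence $t_*$ is finite. By Theorem \ref{apriori} and Proposition \ref{bounds}, the norms $\|\pr_t\Phi\|_2$, $\|\nabla_A\Phi\|_2$, $\|\Phi\|_3$ and $\|A\|_6$ are bounded. Hence $|\Phi|_1$ is bounded, and so is $\|A\|_{H^1}$, by integration in time.

Next we bound $A$ in $H^2$. From $dA=*B-\frac12[A\wedge A]$ we get
\[
\|dA\|_{H^1}\les1+\|A\|_6\|A\|_{W^{1,3}}\les1+\|A\|_{H^2}^{1/2}.
\]
Furthermore,
\[
\pr_t(d{*A})=d\big((\pr_t*)A\big)+d_A{*E}-[A\wedge*E].
\]
By \eqref{gauss}, the right side has $H^1$ norm $\les1+\|A\|_{H^2}$. Since $\iota^*A=\ba$ is smooth, the Hodge estimate \eqref{hodge} yields
\[
\|A(t)\|_{H^2}\les1+\|A(t)\|_{H^2}^{1/2}+\int_0^t\|A(s)\|_{H^2}\,ds .
\]
Thus $\|A\|_{H^2}$ is bounded, and so is $|A|_2=\|A\|_{H^2}+|E|_1$.

Finally we apply the linear estimate \eqref{linest} with $k=2$ to \eqref{Phi}, treating the terms which contain $A$ as a source. It gives
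\[
|\Phi|_2(t)\les1+\int_0^t|A|_2\,(1+|\Phi|_2)\,ds,
\]
so $|\Phi|_2$ is bounded too. This contradicts Proposition \ref{local}. Hence \eqref{sys} has a global smooth solution, whether or not the Gauss law holds.

\subsection{The general case}
Fix a finite time interval, and take $r$ so large that $\pr\Si\subset\{d<r\}$. Multiply $A^0$ and $E^0$ by a smooth, compactly supported function equal to $1$ on $\{d\le r\}$. Choose a compact submanifold $\Si'\subset\Si$, with smooth boundary, which contains a neighborhood in $\Si$ of the support of this function. On the new boundary components we impose $\ba=0$. The truncated data are compatible there, since they vanish nearby. They therefore generate a global solution of \eqref{sys} on $\Si'$.

By local uniqueness, the restrictions of these solutions to $\{d<r-t\}$ fit together as $r\to\infty$. Uniqueness also allows us to let the time interval increase to $[0,\infty)$. By \eqref{gauss} and {\bf A2}, the resulting solution satisfies the Gauss law for all time. It thus solves \eqref{YM}, \eqref{Dir}, and Theorem \ref{main} is proved. \qed

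\section{Appendix}

\subsection{Hodge estimates}
On a compact Riemannian $3$-manifold with boundary, every $1$-form $X$ satisfies, for $k\ge1$,
\begin{equation}\label{hodge}
\|X\|_{H^k}\les\|dX\|_{H^{k-1}}+\|d{*X}\|_{H^{k-1}}+\|X\|_2+\|\iota^*X\|_{H^{k-1/2}(\pr\Si)} .
\end{equation}
The same holds with $\iota^*(*X)$ in place of $\iota^*X$; see \cite{Sch}. The constants are uniform for the metrics $g_t$, $0\le t\le t_*$.

\subsection{Coulomb gauges depending on time}
Let $\mathbb B$ be the closed Euclidean unit ball in $\RR^3$. A connection on $\mathbb B$ is \emph{Coulomb} if it is divergence free and tangent to $\pr\mathbb B$. We use Uhlenbeck's theorem \cite{Uh,We}: a smooth connection on $\mathbb B$ whose curvature is sufficiently small in $L^2$ is smoothly gauge equivalent to a Coulomb connection $A'$ with $\|A'\|_{H^1}\les\|F\|_2$.

\begin{lemma}\label{coulomb}
There is $\varepsilon>0$ with the following property. Let $A$ be a smooth connection on $I\times\mathbb B$ whose spatial curvature has $L^2(\mathbb B)$ norm at most $\varepsilon$ for each $t$. Then there is a smooth gauge on $I\times\mathbb B$ in which all four components satisfy $\|A'_\alpha(t)\|_{H^1}\les\|F(t)\|_2$.
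\end{lemma}

\begin{proof}
We first observe that small Coulomb gauges are unique up to a constant. Suppose that $du=uA'-A''u$, where $A'$ and $A''$ are Coulomb and small in $L^3$. Let $u_0$ be the mean of the matrix $u$. Both $u_0A'$ and $A''u_0$ are orthogonal to gradients, so
\[
\|du\|_2^2\les(\|A'\|_3+\|A''\|_3)\,\|u-u_0\|_6\,\|du\|_2 .
\]
The Poincar\'e--Sobolev inequality gives $du=0$. For each $t$ there is thus exactly one transformation $u(t)$ to Uhlenbeck's gauge with $u(t,0)=1$.

To see that $u$ is smooth in $t$, we linearize the Coulomb conditions at $A'(t)$. The result is the Neumann problem for $\dv d_{A'}$ on functions of mean zero. It is coercive because $\|A'\|_3$ is small. By elliptic regularity it is an isomorphism from $H^k$, $k\ge2$, onto the data in $H^{k-2}\times H^{k-3/2}$ which satisfy the solvability condition. The implicit function theorem gives small Coulomb gauges at nearby times, depending smoothly on time in $H^k$. After normalization at the origin they coincide with $u$, by uniqueness. As $k$ is arbitrary, $u$ is smooth.

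A further transformation, depending on $t$ alone and found by solving an ordinary differential equation, makes the mean of $A'_0$ vanish. Now pair the identity $F_{0i}=\pr_tA'_i-\pr_iA'_0+[A'_0,A'_i]$ with $\pr_iA'_0$. The term $\pr_tA'_i$ drops out by the Coulomb conditions. We obtain
\[
\|\nabla A'_0\|_2\les\|F\|_2+\varepsilon\|A'_0\|_6,
\]
and the last term can be absorbed.
\end{proof}

\subsection{Local existence}
On a compact $\Si$ consider the linear problem
\begin{equation}\label{lin}
*\pr_t(*\Phi)-i\curl\Phi=f,\qquad\iota^*\re\Phi=0 .
\end{equation}
It is symmetric hyperbolic, its boundary matrix has constant rank, and its boundary condition is maximally dissipative; this is checked in \cite{DGM}. For such a system, smooth data and a smooth source satisfying the compatibility conditions of all orders give a unique smooth solution \cite{Ra,Gu,Se}.

\begin{lemma}
For $k\ge1$, on a bounded time interval, smooth solutions of \eqref{lin} satisfy
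\begin{equation}\label{linest}
|\Phi|_k(t)\les|\Phi|_k(0)+|f|_{k-1}(0)+\int_0^t|f|_k\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y(t)$ be the right side plus $\int_0^t|\Phi|_k\,ds$. Integration in time gives $|\Phi|_{k-1}+|f|_{k-1}\les Y$. The energy identity \eqref{enid} for $\pr_t^k\Phi$, with $A=0$, gives $\|\pr_t^k\Phi\|_2\les Y$. From \eqref{lin},
\[
\pr_t(d{*\Phi})=d{*f},\qquad\pr_t\,\iota^*(*\im\Phi)=\iota^*(*\im f).
\]
Let $0\le j<k$. We integrate these identities if $j=0$, and differentiate them $j-1$ times otherwise. This bounds by $O(Y)$ the divergence of $\pr_t^j\Phi$ in $H^{k-j-1}$ and the normal trace of $\im\pr_t^j\Phi$ in $H^{k-j-1/2}$. The equation bounds the curl of $\pr_t^j\Phi$ in $H^{k-j-1}$ by $O(Y+\|\pr_t^{j+1}\Phi\|_{H^{k-j-1}})$. By \eqref{hodge} and downward induction on $j$, we get $|\Phi|_k\les Y$. Gronwall's inequality finishes the proof.
\end{proof}

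\begin{proof}[Proof of Proposition \ref{local}]
In terms of $W=(A,\Phi)$, the system \eqref{sys} consists of $\pr_tA=\re(\Phi+\Theta)$ and of \eqref{lin} with $f=f_0+i*[A\wedge(\Phi+\Theta)]$, where $f_0$ is a fixed smooth form. By the Sobolev inequality,
\[
|uv|_2\les|u|_2|v|_2,\qquad|uv|_k\les|u|_k|v|_{k-1}+|u|_{k-1}|v|_k\quad(k\ge3).
\]
Begin the Picard iteration with a smooth $W_0$ whose Taylor series at $t=0$ is the one dictated by the equations. Every iterate has this same Taylor series. The compatibility conditions therefore hold at each step, and all the iterates are smooth. By \eqref{linest}, for $k\ge2$,
\begin{equation}\label{tame}
|W_{l+1}|_k(t)\le C_k+C_k\int_0^t\big(1+|W_l|_{\max(k-1,2)}\big)\big(1+|W_l|_k\big)\,ds .
\end{equation}
With the corresponding estimate for differences, this shows that the iteration is bounded and contracts in $\sup_t|\cdot|_2$ on a short time interval. For $k\ge3$ the inequality \eqref{tame} is linear in the highest norm. By induction on $k$, the iterates are bounded in every $|\cdot|_k$ on the same interval, and so the limit is smooth.

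A smooth solution satisfies \eqref{tame} with $W_{l+1}=W_l=W$. If $|W|_2$ is bounded on $[0,t_*)$, the same induction bounds every $|W|_k$. Then $W$ is smooth up to $t=t_*$ and satisfies the compatibility conditions there. The first part of the proof continues it beyond $t_*$.
\end{proof}

\end{document}
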